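\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{geodesic_thm}{Geodesic Concentration Theorem~\ref{thm:geodesic}}
\newtheorem*{walk_thm}{Walk Concentration Theorem~\ref{thm:walk}}
\newtheorem*{universal_thm}{Entropy Upper Bound Theorem~\ref{thm:universal}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Ex{\mathbf E}
\newcommand\cl{\textnormal{cl}}
\newcommand\scl{\textnormal{scl}}
\newcommand\A{\mathcal A}
\newcommand\bms{\mathfrak m}
\newcommand\e{\epsilon}

\begin{document}

\title{Entropy and concentration of scl}
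\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a random homologically trivial element of length $n$ in a nonelementary hyperbolic group has stable commutator length $(h/6+o(1))n/\log n$ and commutator length $(h/4+o(1))n/\log n$, where $h$ is the growth exponent. The same formulas hold for finitely supported symmetric random walks on acylindrically hyperbolic groups, with $h$ the asymptotic entropy. For such walks on arbitrary groups they hold as upper bounds. This proves the concentration and norm conjectures of Calegari--Maher, and the conjectures of Calegari--Walker on hyperbolic groups and closed hyperbolic manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper finds the constant in the growth law for stable commutator length on random elements of groups with hyperbolic features. The constant is one sixth of the entropy. For commutator length itself it is one quarter of the entropy, so that stabilization typically saves a third of the genus.

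\subsection{From compression to concentration}

Calegari--Maher \cite{CM} proved that $\scl$ is trapped between two multiples of $n/\log n$, both for random geodesics of length $n$ in hyperbolic groups and for random walks on groups with suitable acylindrical actions. For walks they conjectured that $\scl\cdot\log n/n$ concentrates at a constant, and tentatively proposed one sixth of the entropy as its value.

Calegari--Walker \cite{CW} proved concentration at $\log(2k-1)/6$ for random reduced words in a free basis of the free group of rank $k$. They conjectured the corresponding formula for hyperbolic groups and closed hyperbolic manifolds. We know of no earlier determination of the constant beyond free groups, and of none for $\cl$. The opposite regime, where the genus is fixed and the length grows, is studied in \cite{ES,CCN}.

\subsection{Summary of results}

When $G$ acts by isometries on a geodesic $\delta$-hyperbolic space $X$ with basepoint $o$, we put $|g|=d_X(o,go)$. We use two models of a random element $g$ of length $n$, each with an entropy $h$.

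In the \emph{geodesic model}, $G$ is a nonelementary hyperbolic group acting properly and cocompactly on a proper space $X$, such as any of its Cayley graphs. We put $B_r=\{g:|g|\le r\}$ and $h=\lim r^{-1}\log|B_r|$, and $g$ is uniform in $B_n$.

In the \emph{walk model}, $G$ is any group, $\mu$ is a symmetric probability measure with finite support $S$, and $g$ has law $\mu^{*n}$. Here $h=\lim H(\mu^{*n})/n$, where $H$ is Shannon entropy. We call the walk \emph{WPD} if $G$ acts on some $X$ so that $\langle S\rangle$ contains two independent loxodromics, one of which, $f_0$, is WPD in the sense of \cite{BeFu}. This means that for each $R$ and all large $j$, only finitely many elements of $G$ move both $o$ and $f_0^jo$ by at most $R$.

In both models the estimates we are after are
\begin{equation}\label{eq:main}
\Bigl|\scl(g)\frac{\log n}n-\frac h6\Bigr|\le\e,\qquad
\Bigl|\cl(g)\frac{\log n}n-\frac h4\Bigr|\le\e .
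\end{equation}

\begin{geodesic_thm}
In the geodesic model there is $\Delta$ with the following property. Let $g$ be uniform among the elements of $[G,G]$ with $n-\Delta\le|g|\le n$. For each $\e>0$ there is $c>0$ so that, for large $n$, \eqref{eq:main} holds with probability at least $1-e^{-n^c}$.
\end{geodesic_thm}

This closes the gap between the two constants in the Hyperbolic Geodesic Theorem of \cite{CM}. Corollary~\ref{cor:manifold} is the version for closed geodesics in hyperbolic manifolds.

\begin{walk_thm}
Let $g$ come from a WPD walk of even length $n$, conditioned on $g\in[G,G]$. For each $\e>0$ there is $c>0$ so that, for large $n$, \eqref{eq:main} holds with probability at least $1-e^{-cn/\log^2n}$.
\end{walk_thm}

Every nondegenerate triple in the sense of \cite{CM} gives a WPD walk. Indeed, positive drift and the absence of finite orbits at infinity give independent loxodromics, and orbit acylindricity makes them WPD. So the theorem proves the Concentration Conjecture of \cite{CM}. It also applies whenever $S$ generates an acylindrically hyperbolic group $G$ \cite{Osin}. An example is $\textnormal{Out}(F_k)$ for $k\ge3$ \cite{BeFe}, for which \cite{CM} left even the order of growth open. Theorem~\ref{thm:norm} treats linear combinations of independent random elements in both models, and proves the Norm Conjecture of \cite{CM}.

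The upper bounds for walks need no geometry.

\begin{universal_thm}
Let $g$ come from the walk model on any group, with $n$ even, conditioned on $g\in[G,G]$. For each $\e>0$ there is $c>0$ so that, for large $n$, with probability at least $1-e^{-cn/\log^2n}$,
$$\scl(g)\le(h/6+\e)n/\log n\quad\text{and}\quad\cl(g)\le(h/4+\e)n/\log n.$$
\end{universal_thm}

The universal bound of \cite{CM} has the entropy of the covering walk on a free group in place of $h$.

\subsection{Outline and sources}

In \S\ref{sec:scl} we bound $\cl$ and $\scl$ from above in terms of the statistics of a factorization. The bound for $\scl$ is a dual form of the tripod construction of \cite{CW}.

In \S\ref{sec:hyperbolic} we show that a surface with long geodesic boundary is mostly made of thin bands. Minimal cut systems and the subdivision of polygons are ideas of Olshanskii \cite{Ol1,Ol2}. We also show that Patterson--Sullivan measure is almost stationary for a \emph{symmetric} measure on a thin annulus. Exact stationarity, without these two requirements, is due to Connell--Muchnik \cite{CoMu}.

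In \S\ref{sec:lower} we prove the lower bounds in both models, by showing that a surface of small genus would give too short a description of $g$. The fans used there play the role of the combs of \cite{CW}, and the use of acylindricity to control anti-aligned segments goes back to \cite{CM}.

In \S\ref{sec:geodesic} we find good factorizations of random geodesics, using a multiscale tiling in the style of Ornstein--Weiss \cite{OW} and Blackwell's method for balancing vectors \cite{Bl}. Random walks are treated in \S\ref{sec:walk}.

Throughout, $\|\cdot\|$ is the $\ell^1$ or total variation norm. The letters $C,c$ denote positive constants which do not depend on $n$ and may change from line to line.

\section{Stable commutator length}\label{sec:scl}

\subsection{Surfaces and quasimorphisms}

Our reference is \cite{Cal}. For $g\in[G,G]$, $\cl(g)$ is the least number of commutators with product $g$, and $\scl(g)=\lim\cl(g^k)/k$. Let $g_1,\dots,g_d\in[G,G]$ and let $t_i$ be positive integers. Then $\scl(\sum t_ig_i)$ is the limit of $1/k$ times the least genus of a connected oriented surface in a $K(G,1)$ whose $d$ boundary components represent the $g_i^{kt_i}$. This extends to a seminorm on real linear combinations, in which $g^{-1}=-g$. For $y\in[G,G]$ we have $\scl(gy-g)\le\cl(y)$.

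The defect of $\psi:G\to\R$ is $D(\psi)=\sup|\psi(xy)-\psi(x)-\psi(y)|$. We use Bavard duality \cite{Bav} in its inhomogeneous form (see the proof of \cite{Cal}, Thm.~2.70):
$$4\,\scl(g)=\lim_{k\to\infty}\frac1k\sup_{D(\psi)\le1}|\psi(g^k)|.$$
Call $\psi$ \emph{normalized} if $D(\psi)\le1$ and $\psi(x^{-1})=-\psi(x)$ for all $x$. If $D(\psi)\le1$, then $|\psi(g^k)|\le k(|\psi(g)|+1)$, and $(\psi(x)-\psi(x^{-1}))/2$ is normalized and within $1$ of $\psi$. Therefore
\begin{equation}\label{eq:bavard}
4\,\scl(g)\le2+\sup\{\psi(g):\psi\text{ normalized}\}.
\end{equation}

Fix a finite symmetric set $S\subset G$, and write $|\cdot|_S$ for word length in $\langle S\rangle$.

\begin{lemma}\label{lem:linear}
There is $C$ so that $\cl(y)\le C|y|_S$ for all $y\in\langle S\rangle\cap[G,G]$.
\end{lemma}
\begin{proof}
Fix words whose exponent sums form a basis of the kernel of $\Z^S\to H_1(G)$. Multiplying a shortest word for $y$ by $O(|y|_S)$ of these words and their inverses makes all exponent sums zero. A word with zero exponent sums has commutator length at most its length.
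\end{proof}

\subsection{Matchings and tripods}

Consider a factorization $g=u_1\cdots u_N$ into \emph{blocks} $u_i\in\langle S\rangle$. Its \emph{pair count} is the measure $Q=\sum_{i<N}\delta_{(u_i,u_{i+1})}$. A \emph{matching} is a family of disjoint pairs $\{i,j\}$ with $u_iu_j=1$. Its \emph{remainder} is the sum of $1+|u_i|_S$ over the unmatched indices.

\begin{proposition}\label{prop:factor}
Suppose $g\in[G,G]$ has such a factorization, with a matching of remainder $\varrho$. Let $\lambda$ be any symmetric probability measure on $G$. Then
$$\cl(g)\le N/4+C\varrho,\qquad \scl(g)\le N/12+C\bigl(1+\varrho+\|Q-N\lambda\otimes\lambda\|\bigr),$$
where $C$ depends only on $G$ and $S$.
\end{proposition}
\begin{proof}
The product $y_0$ of the unmatched blocks lies in $[G,G]$, so $\cl(y_0)\le C\varrho$. Moving the unmatched blocks to the right costs one commutator each. The matched blocks label a polygon which glues up to an oriented surface with one face and at most $N/2$ edges, so of genus at most $N/4$. This proves the first bound.

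Let $\psi$ be normalized. Then $\sum\psi(u_i)\le\psi(y_0)+\varrho\le4\,\cl(y_0)+\varrho\le C\varrho$. Put $p_i=u_1\cdots u_i$ and
$$r_i=\psi(p_i)-\psi(p_{i-1})-\psi(u_i),\qquad B(i,j)=\psi(p_ip_j^{-1})-\psi(p_i)+\psi(p_j).$$
The function $B$ is antisymmetric. The quantities $|r_i|$, $|B(i,j)|$ and $|B(i,j)+B(j,l)+B(l,i)|$ are all at most $1$. If $u_iu_j=1$ then $p_{i-1}p_j^{-1}=p_ip_{j-1}^{-1}$, and hence
\begin{equation}\label{eq:joint}
r_i+r_j=B(i-1,j)+B(j-1,i).
\end{equation}

Give each index $1\le a<N$ the \emph{type} $(u_a^{-1},u_{a+1})$. Choose $x,y,z$ independently with law $\lambda$. Then choose indices $a,b,c$ of types $(x,y)$, $(y,z)$, $(z,x)$, uniformly and independently. An index is undefined if its type does not occur, and we let $B$ be $0$ when an argument is undefined. By cyclic symmetry, $\Ex B(a,b)\le1/3$.

Let $\alpha_y$ and $\beta_y$ be the laws of $a+1$ and $b$ given $y$; these have mass at most $1$. Let $U_y$ give mass $1/N$ to each $i$ with $u_i=y$. Put $\eta=\|Q/N-\lambda\otimes\lambda\|$, so that $\eta\ge1/N$. Comparing type by type gives
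$$\sum_y\|\lambda(y)\alpha_y-U_y\|\le2\eta,\qquad\sum_y\|\lambda(y)\beta_y-U_{y^{-1}}\|\le2\eta.$$
As $\lambda$ is symmetric, the law $\sum\lambda(y)\alpha_y\otimes\beta_y$ of $(a+1,b)$ is within $4\eta$ of $\theta=\sum\lambda(y)\alpha_y\otimes\alpha_{y^{-1}}$. The measure $\theta$ is invariant under exchanging coordinates and is supported on pairs with $u_iu_j=1$. Its marginals are within $3\eta$ of uniform. Integrating \eqref{eq:joint} against $\theta$ gives $N^{-1}\sum r_i\le1/3+7\eta$. Since $\psi(g)=\sum r_i+\sum\psi(u_i)$, the second bound follows from \eqref{eq:bavard}.
\end{proof}

\section{Hyperbolic spaces and groups}\label{sec:hyperbolic}

We take triangles in $X$ to be $\delta$-thin: points identified in the comparison tripod are at most $\delta$ apart. The letter $D$ denotes constants depending only on $\delta$. For each $x\in G$ fix a unit speed geodesic $\gamma_x$ from $o$ to $xo$. Gromov products $(x|y)$ are based at $o$, with group elements standing for orbit points.

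\subsection{Bands in surfaces}

Regard a geodesic polygon in $X$ as a disk whose boundary is mapped to $X$. A \emph{band} is an embedded rectangle in the disk, two opposite sides of which are segments of equal length in sides of the polygon, with opposite points at distance at most $D$ in $X$. These two segments run antiparallel.

\begin{lemma}\label{lem:polygon}
A geodesic $K$-gon contains at most $DK$ disjoint bands which cover all but $DK$ of its perimeter.
\end{lemma}
\begin{proof}
Suppose $K>24$. Divide the boundary into three paths, each with at most $\lceil K/3\rceil$ sides. Each path contains the geodesic joining its ends in its $\delta\lceil\log_2K\rceil$-neighborhood. So there are three points, one on each path, at mutual distances at most $D\log K$. They divide the boundary into three arcs. Cut off the arc meeting the most sides by a geodesic chord. The two resulting polygons have $K'$ and $K''$ sides, where $K'+K''\le K+4$ and $4\le K',K''\le2K/3+3$.

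Define the size of a polygon to be its number of sides minus $4$. The two new sizes have sum at most the old size, and each is at most $3/4$ of it. Repeat until every piece has at most $24$ sides. The polygons that get cut and have size in $(s,4s/3]$ are pairwise non-nested, so there are at most $K/s$ of them. Summing over a geometric progression of $s$, we find $O(K)$ chords, of total length at most $DK$.

Triangulate each final piece, and in each triangle join the points identified in the comparison tripod. Concatenating across diagonals gives boundedly many bands in each piece. After slight trimming they are disjoint and cover all but length $1$ of its perimeter. Finally, discard the parts of bands that end on chords.
\end{proof}

In the next statement triangulations may have loops and multiple edges. Each edge has two \emph{half-edges}, one at each end.

\begin{proposition}\label{prop:bands}
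Let $\Sigma$ be a compact connected oriented surface whose boundary is divided by corners into $K$ sides, with at least three on each component. Suppose $\Sigma$ maps to a $K(G,1)$, taking corners to the basepoint and each side $v$ to a loop $x_v\in G$.

Then $\Sigma$ has a triangulation with one vertex on each side, no other vertices, and $T=K-2\chi(\Sigma)$ triangles, together with a possibly empty interval $I_e\subset[0,|x_v|]$ for each half-edge $e$ at $v$, so that:
\begin{enumerate}
\item the intervals at a given vertex are disjoint;
\item if half-edges $e$ at $v$ and $e'$ at $v'$ form an edge, then either both intervals are empty, or for some $y\in G$ the initial point of each of $\gamma_{x_v}(I_e)$ and $y\gamma_{x_{v'}}(I_{e'})$ is within $D$ of the terminal point of the other;
\item $\sum_v|x_v|-\sum_e|I_e|\le DT$.
\end{enumerate}
\end{proposition}
\begin{proof}
Map the boundary of the universal cover of $\Sigma$ equivariantly to $X$, taking lifts of $v$ to translates of $\gamma_{x_v}$. Define the length of a proper arc in $\Sigma$ to be the distance in $X$ between the ends of a lift. Consider systems of $1-\chi(\Sigma)$ disjoint arcs which avoid the corners and cut $\Sigma$ into a disk $P$. Choose one whose total length is within $1$ of the infimum. Lift $P$ and map the arcs to geodesics. This makes $P$ a geodesic polygon with $O(T)$ sides, in which each arc appears twice. Apply Lemma~\ref{lem:polygon}, and let $D_0$ be its constant.

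Suppose a band joins a point $p\in\partial\Sigma$ to a point $q$ on a copy of an arc $\alpha$. One of the two arcs in $P$ from $p$ to the ends of this copy separates the two copies of $\alpha$. Call it $\alpha'$, and let $q'$ be the end of $\alpha$ that it reaches. After a small perturbation, replacing $\alpha$ by $\alpha'$ gives another system that cuts $\Sigma$ into a disk. The length of $\alpha'$ is at most $D_0+d_X(q,q')$. By our choice of system, $q$ is within $D_0+2$ of the other end of $\alpha$. So the bands that end on arcs cover at most $DT$ of $\partial\Sigma$, and we discard them.

A band which is isotopic into a single side pairs two subsegments of one geodesic in opposite directions, so its width is at most $D_0$. Discard these too. Call two remaining bands parallel if they are isotopic through bands with ends in the interiors of sides. Replace each parallel class by the rectangle between its outermost members. Add arcs, disjoint from these rectangles, to get a maximal system of disjoint, essential, nonparallel arcs with ends in the sides.

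Shrink each side to a vertex and expand each corner to a boundary edge. The system becomes a triangulation, and it has $K-2\chi(\Sigma)$ triangles by Euler's formula. Let the $I_e$ be the ends of the rectangles, with empty intervals for the added arcs.
\end{proof}

\subsection{Counting in hyperbolic groups}

For the rest of this section we are in the geodesic model. Coornaert \cite{Coo} proved that $C^{-1}e^{hr}\le|B_r|\le Ce^{hr}$.

Let every point of $X$ be within $\rho$ of $Go$, and put $B'_r=B_{r+2\rho}$. For $x\in G$ choose a \emph{path} $p_t(x)\in G$, $t=0,1,2,\dots$, with $p_0(x)=1$, with $p_t(x)o$ within $\rho$ of $\gamma_x(\min(t,|x|))$, and with $p_t(x)=x$ for $t\ge\max(1,|x|)$. The \emph{increment} $x_{[a,b]}=p_a(x)^{-1}p_b(x)$ lies in $B'_{b-a}$. The path of this increment, translated by $p_a(x)$, stays uniformly close to the path of $x$ over $[a,b]$. We use two further facts.

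\emph{Splitting.} If $x$ is uniform in $B'_r$ or $B_r$, and $[0,r]$ is divided into $q$ intervals of lengths $r_i$, then the joint law of the increments is at most $C^q$ times the uniform measure on $\prod B'_{r_i}$. This holds because the increments determine $x$ up to boundedly many choices.

\emph{Gluing.} There is a finite set of \emph{connectors} such that for all $x,y$ some connector $e$ has $|xey|\ge|x|+|y|-C$. To see this, take high powers of three independent loxodromics; each of $x$ and $y$ rules out at most one. The path of $xey$ is uniformly close to the concatenated paths of $x$ and $y$. In particular, if $|x|$ is known up to a bounded error, then $xey$ determines $(x,y)$ up to boundedly many choices.

\subsection{Symmetric measures and the boundary}

Let $\nu$ be a Patterson--Sullivan probability measure on $\partial G$. By \cite{Coo}, $\nu\{\eta:(x|\eta)\ge s\}\le Ce^{-hs}$ for all $x$ and $s$. Moreover, for suitable $C$ the \emph{shadow} $\{\eta:(x|\eta)\ge|x|-C\}$ has measure at least $ce^{-h|x|}$.

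Let $\partial^2G$ be the space of distinct pairs in $\partial G$. For $\varphi\in C_c(\partial^2G)$ put $\varphi_u(\xi,\eta)=\varphi(u^{-1}\xi,u^{-1}\eta)$ if $(u|\eta)\ge|u|/2$, and $\varphi_u(\xi,\eta)=0$ otherwise.

\begin{theorem}[Bader--Furman \cite{BF}, \S1]\label{thm:BF}
The class of $\nu\times\nu$ contains a $G$-invariant Radon measure $\bms$ on $\partial^2G$, unique up to scale. There is $c_0>0$ so that for each $\varphi\in C_c(\partial^2G)$, almost everywhere
$$\lim_{L\to\infty}\frac1L\sum_{|u|\le L}\varphi_u=c_0\int\varphi\,d\bms.$$
\end{theorem}

In \cite{BF} the sum is indexed by the Busemann function, which on the nonzero terms differs from $\pm|u|$ by a bounded amount. Their assumption that $G$ acts faithfully on $\partial G$ is arranged by dividing by a finite normal subgroup. By uniqueness, $\bms$ is invariant under exchanging coordinates.

\begin{lemma}\label{lem:stationary}
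There are symmetric probability measures $\lambda_L$, supported on elements with $(1-o(1))L\le|u|\le L$, so that $\|\lambda_L*\nu-\nu\|\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Fix a small $\e>0$ and put $U=\{u:(1-\e)L<|u|\le L\}$. Let $\omega=d(\nu\times\nu)/d\bms$. Choose a symmetric nonnegative $\varphi\in C_c(\partial^2G)$ with $\int|\varphi-\omega|\,d\bms\le\e$, and extend it by zero to the diagonal. For $u\in U$ define the measure $\sigma_u=\varphi\,\varphi_u\,\bms$, and let $\kappa(u)$ be its mass. It lives on geodesics that pass near $o$ and later near $uo$. For large $L$, the map $(\xi,\eta)\mapsto(u^{-1}\eta,u^{-1}\xi)$ therefore takes $\sigma_u$ to $\sigma_{u^{-1}}$. In particular $\kappa(u)=\kappa(u^{-1})$.

Choose $\zeta_u\in\partial G$ in the shadow of $u^{-1}$, and put $a_u(\eta)=\varphi(\zeta_u,u^{-1}\eta)$. Let $(\xi,\eta)$ range over a compact subset of $\partial^2G$, and let $|u|$ be large. Both $\varphi_u(\xi,\eta)$ and $a_u(\eta)$ vanish unless $uo$ is boundedly close to the ray from $o$ to $\eta$. In that case $(u^{-1}\xi|\zeta_u)\ge|u|-C$. By uniform continuity, $\sum_U|\varphi_u-a_u|=o(L)$ uniformly on the compact set.

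Put $Z=c_0\e L\int\varphi\,d\bms$. Theorem~\ref{thm:BF} now gives $Z^{-1}\sum_Ua_u\to1$ almost everywhere, and these functions are uniformly bounded. We have $\sigma_u-a_u(\nu\times\nu)=(\varphi_u-a_u)\varphi\,\bms+a_u(\varphi-\omega)\bms$. By dominated convergence,
\begin{equation}\label{eq:product}
\sum_{u\in U}\|\sigma_u-a_u(\eta)\,(\nu\times\nu)\|\le(\e+o(1))Z.
\end{equation}

Let $\nu_u$ be the second marginal of $\sigma_u$. Taking second marginals in \eqref{eq:product} gives $\|Z^{-1}\sum\nu_u-\nu\|\le\e+o(1)$. On the other hand, $u^{-1}\nu_u$ is the first marginal of $\sigma_{u^{-1}}$, and the first marginal of $a_{u^{-1}}(\eta)(\nu\times\nu)$ is a multiple of $\nu$. So \eqref{eq:product} also gives $\sum\|\nu_u-\kappa(u)\,u\nu\|\le(2\e+o(1))Z$. Normalizing $\kappa$ to have mass $1$ gives a symmetric measure $\lambda$ on $U$ with $\|\lambda*\nu-\nu\|\le6\e+o(1)$. Now let $\e\to0$ slowly.
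\end{proof}

\section{Lower bounds for $\scl$ and $\cl$}\label{sec:lower}

In this section we work in the geodesic model or with a WPD walk. Fix a small $\e>0$ and put
$$h'=h-\e,\qquad m=\log n/h',\qquad w=\lfloor n^\e\rfloor.$$
We take $n$ large in terms of all other choices. The constants implied by $O(\e)$ depend only on $h$.

\subsection{Windows and markers}

Divide $[0,n]$ into \emph{windows} with lengths between $w$ and $2w$. We attach to $g$ a path from $1$ to $g$, indexed by $[0,n]$. For a walk it is the sample path. In the geodesic model, we take the increments of $g$ over the windows and concatenate their own paths, moving the last point of each so that it ends at the right element.

There are probability measures $\pi_t$ on $G$ with the following property.
\begin{quote}
(I) For every division of $[0,n]$ into $q$ intervals of lengths $r_i$, the joint law of the increments is at most $C^q\prod\pi_{r_i}$.
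\end{quote}
For a walk take $\pi_t=\mu^{*t}$. In the geodesic model take the uniform measure on $B_{t+C}$, and argue as for splitting.

We will choose $R>0$, then $f\in G$, then $A>0$. Put $\ell=|f|$ and $R_1=2R+D$, with $D$ large in terms of $\delta$. For $x\in G$ define
$$M(x)=\{u\in G: uo\text{ and }ufo\text{ are within }R_1\text{ of }\gamma_x\},\qquad N(x)=M(x)^{-1}M(x).$$

\begin{definition}\label{def:regular}
Normalize a window to be $[0,w']$, with path $1=p_0,\dots,p_{w'}=x$. It is \emph{regular} if there are times $a$, called \emph{markers}, and numbers $z_a\in[0,|x|-\ell]$ with $z_b\ge z_a+1$ for $a<b$, so that:
\begin{enumerate}
\item $p_ao$ is within $R$ of $\gamma_x(z_a)$, and $p_afo$ is within $R$ of $\gamma_x(z_a+\ell)$;
\item $\pi_{b-a}(p_a^{-1}p_b)\le Ae^{-h'(b-a)}$ for markers $a<b$;
\item the \emph{short gaps}, meaning the intervals of length at most $A$ between consecutive markers, have total length at least $(1-\e)w'$;
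\item $p_a^{-1}p_b\notin N(p_a)\cup N(p_b^{-1}x)$ for markers with $b-a\ge5\log w/h'$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
We can choose $R,f,A$ so that $|N(x)|\le C(1+|x|)^2$ for all $x$, and so that with probability at least $1-e^{-n^c}$ the regular windows have total length at least $(1-\e)n$.
\end{lemma}
\begin{proof}
In the geodesic model take $R=\rho$ and $f=1$. The bound on $N(x)$ holds by properness. Let every $a<\min(w',|x|)$ be a marker, with $z_a=a$. For large $A$, conditions (1)--(3) hold with probability tending to $1$ when $x$ is uniform in $B'_{w'}$.

For a walk, let $(p_t)_{t\in\Z}$ be the two-sided sample path, with $p_0=1$. Almost surely $p_to$ converges in $\partial X$ as $t\to\infty$, and the law of the limit has no atoms (\cite{MT}, Thm.~1.1; see \cite{GST} for nonseparable $X$). So there is $R_0$ such that, with positive probability, $(p_t|f_0^j)\le R_0$ for all $t\ge0$ and $j\in\Z$. Let $R$ be a large multiple of $R_0+\delta+1$.

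Let $f$ be a power of $f_0$ so high that $\ell>10R$ and only finitely many elements move both $o$ and $fo$ by at most $2R_1+2$. For $u\in M(x)$, record integer points of $\gamma_x$ within $R_1+1$ of $uo$ and $ufo$. There are $O(1+|x|)$ possible records, and each comes from boundedly many $u$. This gives the bound on $N(x)$.

Choose $k$ with $\mu^{*k}(f)>0$. Call $a\in k\Z$ a marker if $p_a^{-1}p_{a+k}=f$ and
$$(p_a^{-1}p_s|f)\le R_0\quad(s\le a),\qquad(f^{-1}|p_{a+k}^{-1}p_t)\le R_0\quad(t\ge a+k),$$
and if $\mu^{*t}(p_a^{-1}p_{a+t})\le A_0e^{-h't}$ for all $t\ge0$. The first three conditions are independent and have positive probability. By the Shannon theorem for random walks \cite{KV}, $-t^{-1}\log\mu^{*t}(p_t)\to h$ almost surely. So the last condition has probability tending to $1$ as $A_0\to\infty$. For large $A_0$ the markers thus form a stationary ergodic set of positive density. For large $A\ge A_0$, their short gaps have density greater than $1-\e/2$.

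If $0\le a$ and $a+k\le t$, the broken geodesic through $o,p_ao,p_afo,p_to$ has a long middle segment and Gromov products at most $R_0$ at both corners. So $[o,p_to]$ passes near both corners, and $|p_t|\ge|p_a|+\ell-R$. Take the markers $a$ with $[a,a+k]$ in the window, omit the last, and put $z_a=|p_a|$. Conditions (1)--(3) then hold with probability tending to $1$.

In either model, apply (I) to a single window. The probability that some pair $a<b$ satisfies (2) and violates (4) is at most $Cw^2\cdot w^2\cdot Aw^{-5}$, which tends to $0$. So a window is irregular with probability $o(1)$. If there are $K$ windows, then by independence or splitting, the probability that $\e K/2$ of them are irregular is at most $(2C\cdot o(1))^K\le e^{-K}$.
\end{proof}

\subsection{Copying}

Fix $d$ and $\Lambda$, and let $g_1,\dots,g_d$ be independent, of lengths $n_i\in[n/\Lambda,n]$. Divide each into windows as above, with the same $w$. The \emph{element} of a window is the increment over it.

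A \emph{scheme} consists of an ordered list of $s\ge1$ distinct windows and $q$ \emph{targets}. The targets are time intervals with disjoint interiors, each lying in a listed window. Each target has a \emph{source}, which is a window earlier in the list than its own. Let $\Theta$ be the total length of the targets. The scheme \emph{occurs} if, for every target $[a,b]$, the increment $y$ over $[a,b]$ satisfies $\pi_{b-a}(y)\le Ae^{-h'(b-a)}$ and lies in $N(x)$, where $x$ is the element of the source.

\begin{lemma}\label{lem:scheme}
A given scheme occurs with probability at most $C^sw^{3q}e^{-h'\Theta}$. With probability at least $1-e^{-n^c}$, every scheme with $s,q\le3w$ that occurs satisfies
\begin{equation}\label{eq:scheme}
\Theta\le m(s+8\e q)+\e w/h'.
\end{equation}
\end{lemma}
\begin{proof}
Apply (I) to the division by all endpoints of listed windows and targets. Sum over the increments of the targets, beginning with the last window in the list. With its source held fixed, a target contributes at most $Cw^2Ae^{-h'(b-a)}$. Every other interval contributes at most $1$. This proves the first claim.

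There are at most $(dn/w)^sw^{5q}$ schemes with given $s,q\le3w$. So the probability that one with $h'\Theta>s\log n+8q\log w+\e w$ occurs is at most $(3w+1)^2e^{-\e w}$.
\end{proof}

\subsection{Weights and fans}

\begin{proposition}\label{prop:lower}
With probability at least $1-e^{-n^c}$ the following holds. If all the $g_i$ lie in $[G,G]$, then for all real $t_i$,
$$\scl\Bigl(\sum t_ig_i\Bigr)\ge\Bigl(\frac h6-O(\e)\Bigr)\frac{\sum|t_i|n_i}{\log n},\qquad
\cl(g_1)\ge\Bigl(\frac h4-O(\e)\Bigr)\frac{n_1}{\log n}.$$
\end{proposition}
\begin{proof}
Both models are invariant under inversion, and $\scl$ is a seminorm. So it is enough to treat positive integers $t_i$. Assume the conclusions of Lemmas~\ref{lem:regular} and~\ref{lem:scheme}.

Let $\Sigma$ be a connected surface with boundary components $g_i^{kt_i}$, and put $\mathcal N=k\sum t_in_i$. Divide its boundary into $K\le\mathcal N/w$ sides, one for each occurrence of a window, and apply Proposition~\ref{prop:bands}. Each vertex is \emph{labeled} by its window. Note that $K\le3T$, and that there are $3T+K$ half-edges.

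\emph{Step 1: weights.} Let $e$ be a half-edge at a vertex with regular label. It \emph{covers} a short gap $[a,a']$ if the range $[z_a,z_{a'}+\ell]$ lies in $I_e$. Let $\tau(e)$ be the total length of the short gaps it covers. At vertices with irregular label put $\tau(e)=0$.

If a short gap is not covered, its range either contains an endpoint of some $I_e$ or misses all the $I_e$ at that vertex. A point lies in at most $\ell+2$ ranges. Each range of the second kind accounts for length at least $1$ in Proposition~\ref{prop:bands}(3). Hence $\sum\tau(e)\ge(1-2\e)\mathcal N-CT$.

If $\tau(e)>0$, let the target of $e$ be the smallest interval $[a,b]$ containing the gaps it covers. Its length is at least $\tau(e)$, and the targets at one vertex have disjoint interiors. Let $v'$ be the other end of the edge. By Proposition~\ref{prop:bands}(2) and thin quadrilaterals, $\gamma_{x_v}(I_e)$ lies within $D$ of a translate of $\gamma_{x_{v'}}$. So $p_a$ and $p_b$ lie in one translate of $M(x_{v'})$, and $p_a^{-1}p_b\in N(x_{v'})$. Thus the target satisfies the conditions for occurring with the label of $v'$ as its source.

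Now suppose both ends have the same label, with element $x$. Each $\gamma_x(z)$ with $z\in I_e$ is within $D$ of $y\gamma_x(z^*)$, for a continuous nonincreasing map $z\mapsto z^*$ from $\R$ to $I_{e'}$. Let $z_\circ$ be its fixed point. If $[z_a,z_b+\ell]\subset I_e$ lies to the right of $z_\circ$, its image lies in $[0,z_a]$. Since $\gamma_x[0,z_a]$ stays within $R+D$ of $\gamma_{p_a}$, we get $p_a^{-1}p_b\in N(p_a)$. If it lies to the left, then similarly $p_a^{-1}p_b\in N(p_b^{-1}x)$. By Definition~\ref{def:regular}(4),
$$\tau(e)\le10\log w/h'+A(\ell+2)\le11\e m.$$
Reset $\tau$ to zero on all edges whose ends have equal labels. The total weight $W=\sum\tau(e)$ then satisfies
\begin{equation}\label{eq:W}
W\ge\mathcal N-O(\e)(mT+\mathcal N).
\end{equation}

\emph{Step 2: one fan.} Let $e_0,\dots,e_J$ be the half-edges at a vertex $v$, in the order given by the orientation, leading to vertices $v_0,\dots,v_J$. The $j$th \emph{angle} at $v$ lies between $e_{j-1}$ and $e_j$. Its \emph{tooth} is the half-edge at $v_j$ on the third side of its triangle. The angle is \emph{new} if the label of $v_j$ differs from the labels of $v,v_0,\dots,v_{j-1}$. It is \emph{usable} if it is new and the labels of $v_{j-1}$ and $v$ differ. Put $\bar\tau=\min(\tau,m)$. We claim that
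\begin{gather}
\sum_j\bigl(\tau(e_j)-\bar\tau(e_j)\bigr)\le O(\e)(mJ+w),\label{eq:fanA}\\
\sum_j\tau(e_j)+\sum_{\text{usable}}\bar\tau(\text{tooth})-m\cdot\#\{\text{new angles}\}\le O(\e)(mJ+w).\label{eq:fanB}
\end{gather}
Both left sides are at most $2w$, so we may assume $J\le w$.

For \eqref{eq:fanA}, take the targets of the $e_j$ with $\tau(e_j)>m$. List their sources, followed by the label of $v$. This scheme occurs and has $s\le q+1$, so \eqref{eq:scheme} gives the claim.

For \eqref{eq:fanB}, list the labels of $v_0,\dots,v_J$ other than that of $v$ in order of first appearance, followed by the label of $v$. Take the targets of the $e_j$ and of the usable teeth, whenever the weight is positive. The tooth targets lie in distinct windows, and each source precedes its target. So this is a scheme, and it occurs. It has $q\le2J+1$ and $s\le\#\{\text{new angles}\}+2$. Again \eqref{eq:scheme} gives the claim, since $m=o(w)$.

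\emph{Step 3: summing.} An angle \emph{contributes} $\bar\tau(\text{tooth})-m$ to \eqref{eq:fanB} if it is usable, $-m$ if it is new and not usable, and $0$ otherwise. In each triangle, the three contributions add up to at least the sum of $\bar\tau(\text{tooth})-m$ over the three angles.

Indeed, an angle can fall short only if it is new and not usable, and then by at most $m$. In that case $v$ and $v_{j-1}$ have the same label, and it is the only such angle in its triangle. The angle of this triangle at $v_j$ is then not new, and its tooth has weight zero. So that angle has a surplus of $m$.

The three teeth of a triangle are the terminal half-edges of its three cyclically oriented sides. Hence every half-edge is a tooth exactly once, except for one on each of the $K$ boundary edges. By \eqref{eq:fanA}, the sum of $\bar\tau$ over all teeth is at least $W-O(\e)(mT+\mathcal N)$. There are $3T$ angles, so summing \eqref{eq:fanB} over the vertices gives
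$$2W\le3mT+O(\e)(mT+\mathcal N).$$
With \eqref{eq:W}, this yields $T\ge(2/3-O(\e))\mathcal N/m$. The genus of $\Sigma$ is at least $(T-K-2d)/4$, and $K=o(\mathcal N/m)$. Dividing by $k$ and letting $k\to\infty$ proves the bound for $\scl$.

\emph{Step 4: commutator length.} Now let $\Sigma$ have the single boundary component $g_1$. Then $\mathcal N=n_1$, and the labels are distinct. We may assume $T\le n$. List all windows in increasing or decreasing order, and on each edge take the target at the later window, if it has one. One of the two orders gives a scheme that occurs with $\Theta\ge W/2$.

This time we count schemes by triangulations. Cutting along the edges not dual to a spanning tree gives a triangulated $(T+2)$-gon with some sides paired. So there are at most $C^Tn^{T/2+1}$ triangulations with $T$ triangles and a marked first vertex. Such a triangulation determines the labels, by their order along the boundary. There are at most $w^{O(T)}$ choices of targets. By the first claim of Lemma~\ref{lem:scheme}, with probability at least $1-e^{-cn}$ every such scheme that occurs has
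$$\Theta\le(1/2+O(\e))mT+\e n_1.$$
With \eqref{eq:W}, this yields $T\ge(1-O(\e))n_1/m$. The genus of $\Sigma$ is at least $(T-K)/4$, and the bound for $\cl$ follows.
\end{proof}

\section{$\scl$ of random geodesics in hyperbolic groups}\label{sec:geodesic}

To apply Proposition~\ref{prop:factor} we need factorizations with two properties. The pair count must be close to a product, and almost all blocks must be matched. A block has length of order $\log n$, so the unmatched proportion must be $o(1/\log n)$. Lemma~\ref{lem:stationary} comes with no rate, so we obtain this precision by a separate balancing argument.

\subsection{Tiling and balancing}

Given $\A\subset B_r$, say that a time interval $[a,a+r]$ is \emph{$K$-covered} for $x$ if $x_{[a,a+r]}\in B_K\A B_K$.

\begin{lemma}\label{lem:cover}
For each $\beta>0$ there are $K,C,\theta>0$ with the following property. Let $r,M$ be positive integers and $|\A|\ge\beta|B_r|$. Then for all but a proportion $Ce^{-\theta M}$ of $x\in B'_{Mr}$, at least $\theta M$ of the intervals $[(i-1)r,ir]$, $1\le i\le M$, are $K$-covered.
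\end{lemma}
\begin{proof}
Fix $\e_0>0$, small in terms of the splitting constant. Call $x\in B'_{jr}$ \emph{bare} if none of its $j$ intervals is $K$-covered. We claim that there are $K$ and $M_0$, depending only on $\beta$ and $\e_0$, so that for some $j<M_0$ the bare elements have proportion at most $\e_0$.

Suppose not. For each $1\le j<M_0$ consider triples consisting of a bare $x\in B'_{jr}$, an element $x'\in\A$, and an element $x''\in B_{(M_0-j-1)r}$. Require each length to be within a constant $C_1(\beta,\e_0)$ of the corresponding radius. Gluing these triples gives at least $ce^{hM_0r}$ elements $z\in B_{M_0r+C}$. There is $K_1(\beta,\e_0)$ so that the $(j+1)$st interval of $z$ is $K_1$-covered, and the path of $z$ is $K_1$-close to that of $x$ up to time $jr$. Take $K=2K_1$. Then the first $K_1$-covered interval of $z$ is the $(j+1)$st, so different $j$ give disjoint sets. Since $c$ does not depend on $M_0$, this is impossible for large $M_0$.

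With $j$ as in the claim, consider the increments of $x\in B'_{Mr}$ over $\lfloor M/j\rfloor$ consecutive intervals of length $jr$. By splitting, the probability that at least half are bare is at most $C(2C\sqrt{\e_0})^{\lfloor M/j\rfloor}\le Ce^{-\lfloor M/j\rfloor}$. Each one that is not bare supplies a $(K+C)$-covered interval for $x$. Enlarge $K$ and take $\theta=1/(4M_0)$.
\end{proof}

\begin{proposition}\label{prop:balance}
Fix $\e,\beta>0$. Let $n$ be large, let $r_0=\lceil\log^5n\rceil$, and let $E$ be a set with $|E|\le n^{1-\e}$. Suppose that for all $r_0\le r\le n$ and $x\in B_r$ we are given a set $V_r(x)\subset\R^E$ of vectors of norm at most $r$. Suppose that for each $r$ and each $v\in\R^E$, at least a proportion $\beta$ of $x\in B_r$ have some $z\in V_r(x)$ with $\langle v,z\rangle\le0$.

Then all but a proportion $e^{-\sqrt n}$ of $g\in B_n$ can be written as $g=y_0x_1y_1\cdots x_qy_q$, with $x_i\in B_{r_i}$, $r_i\ge r_0$ and $z_i\in V_{r_i}(x_i)$, so that
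$$\sum r_i\le n,\qquad\sum(1+|y_i|)\le Cn/\log^3n,\qquad\Bigl\|\sum z_i\Bigr\|\le n^{1-\e/3}.$$
\end{proposition}
\begin{proof}
Take $\theta$ from Lemma~\ref{lem:cover}. Let $J$ be least with $(1-\theta)^J\le\log^{-3}n$, and put $R=r_0^{J+1}=n^{o(1)}$. Subdivide $[0,R]$ into $r_0$ equal intervals, and repeat, $J$ times in all.

Fix $v$, and let $\A_r\subset B_r$ be the set given by the hypothesis. Apply Lemma~\ref{lem:cover}, with $M=r_0$, to the increment of $x\in B'_R$ over each subdivided interval. By splitting, outside a proportion $CRe^{-\theta r_0}\le e^{-\log^4n}$ of $x$, every subdivided interval has at least a proportion $\theta$ of its children $(K+C)$-covered. Call such an $x$ \emph{$v$-good}.

For $v$-good $x$, the maximal covered intervals in this hierarchy fill all but $R/\log^3n$ of $[0,R]$, and there are at most $R/r_0$ of them. They give a factorization of $x$ of the required form, with $\sum(1+|y_i|)\le CR/\log^3n$. Its vector $z=\sum z_i$ has $\|z\|\le R$ and $\langle v,z\rangle\le0$.

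Now process the increments of $g$ over $q'=\lfloor n/R\rfloor$ consecutive intervals of length $R$, starting with $v=0$. If the next increment is $v$-good, factor it as above and add its vector to $v$. Otherwise leave it as one of the $y_i$. At each stage $v$ depends only on earlier increments. By splitting, the probability of at least $q'/\log^3n$ failures is at most $C(2C)^{q'}e^{-q'\log n}\le e^{-\sqrt n}$.

Each step increases $\|v\|_2^2$ by at most $R^2$. So at the end $\|v\|\le\sqrt{|E|nR}\le n^{1-\e/3}$.
\end{proof}

\subsection{Upper bounds}

Let $\lambda=\lambda_L$ be as in Lemma~\ref{lem:stationary}.

\begin{lemma}\label{lem:pieces}
For each $\e>0$ there is $k\ge2/\e$ so that the following holds for all large $L$. Let $F:B_L\times B_L\to[-1,1]$ have mean zero for $\lambda\otimes\lambda$. Then all but a proportion $\e$ of $x\in B'_{kL}$ are products $u_1\cdots u_{k+1}$ of elements of $B_L$ with $\sum_{i\le k}F(u_i,u_{i+1})\le\e k$.
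\end{lemma}
\begin{proof}
Choose $u_1,\dots,u_k$ with law $\lambda$ and $\zeta$ with law $\nu$, independently. By Chebyshev's inequality, $\sum_{i<k}F(u_i,u_{i+1})\le\e k/2$ with probability at least $1-12/(\e^2k)$. Call a product $x_0=u_1\cdots u_k$ with this property good.

The point $\eta_i=u_{i+1}\cdots u_k\zeta$ is independent of $u_i$, and its law is within $o(1)$ of $\nu$ as $L\to\infty$. So with probability $1-o(1)$, all $(u_i^{-1}|\eta_i)\le\sqrt L$. The coarse cocycle identity for Busemann functions then gives
$$2(x_0|\eta_0)-|x_0|=\sum_i\bigl(|u_i|-2(u_i^{-1}|\eta_i)\bigr)+O(k)\ge(1-o(1))kL.$$
Let $\Omega$ be the set of $\eta$ with $(x_0|\eta)\ge kL-L/4$ for some good $x_0$. We have shown that its complement has measure at most $12/(\e^2k)+o(1)$.

Suppose $x\in B'_{kL}$ has $|x|\ge kL-L/4$ and its shadow meets $\Omega$. Then $|x_0^{-1}x|\le L$ for some good $x_0$, and we take $u_{k+1}=x_0^{-1}x$. Shadows of elements with length in $(s-1,s]$ have bounded overlap. So at most $Ce^{hs}\nu(\partial G\setminus\Omega)$ of them miss $\Omega$. Sum over $s$ and choose $k$ large.
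\end{proof}

\begin{proposition}\label{prop:geoupper}
For each $\e>0$ and large $n$, at most $2e^{-\sqrt n}|B_n|$ elements $g\in B_n\cap[G,G]$ violate one of the bounds
$$\scl(g)\le(h/6+O(\e))n/\log n,\qquad\cl(g)\le(h/4+O(\e))n/\log n.$$
\end{proposition}
\begin{proof}
Let $S$ be a finite symmetric generating set. The implied constants here do not depend on $\e$.

For $\cl$, take $L=\lfloor(1-\e)\log n/h\rfloor$ and $E=B_L$, so that $|E|\le n^{1-\e/2}$. Let $V_r(x)$ consist of the vectors $\sum(\delta_{u_i}-\delta_{u_i^{-1}})$ for all factorizations of $x$ into $\lceil r/(L-2\rho)\rceil$ blocks from $B_L$. This set is nonempty, and $V_r(x^{-1})=-V_r(x)$. So Proposition~\ref{prop:balance} applies with $\beta=1/2$.

Factor each $x_i$ according to $z_i$, and count each $y_i$ as an unmatched block. This gives $(1+o(1))n/L$ blocks. Among the blocks of the $x_i$ we can match all but $n^{1-\e/6}+|B_L|$, where the second term allows for elements equal to their inverses. The remainder is $o(n/\log n)$, and Proposition~\ref{prop:factor} gives the bound.

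For $\scl$, take $L=\lfloor(1-\e)\log n/2h\rfloor$ and $E=B_L\times B_L$, so that again $|E|\le n^{1-\e/2}$. Take $k$ from Lemma~\ref{lem:pieces}, and put $N_r=(k+1)\lceil r/kL\rceil$. Let $F$ be as in that lemma, and let $r\ge r_0$. Split $x\in B_r$ into increments over intervals of length $kL$, the last possibly shorter. By splitting, the expected proportion of increments to which the lemma does not apply is $O(\e)$. Each of those is still a product of $k+1$ elements of $B_L$. By Markov's inequality, at least half of the $x\in B_r$ have a factorization into $N_r$ blocks from $B_L$ whose pair count satisfies
\begin{equation}\label{eq:test}
\langle F,Q\rangle\le C_1\e N_r,
\end{equation}
with $C_1$ independent of $\e$ and $F$.

Define the \emph{flip} of $E$ by $(u,u')\mapsto(u'^{-1},u^{-1})$. Let $V_r(x)$ consist of all vectors
$$z=Q-(N_r-1)\lambda\otimes\lambda-Y,$$
where $Q$ is the pair count of a factorization of $x$ into $N_r$ blocks from $B_L$, and $Y$ is flip-invariant with $\|Y\|\le2C_1\e N_r$. The flip takes $V_r(x)$ to $V_r(x^{-1})$.

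Write $v\in\R^E$ as $v_++v_-$, the sum of its invariant and anti-invariant parts. Apply \eqref{eq:test} to $v_+$ minus its mean, divided by $2\|v_+\|_\infty$. Choose $Y$ with $\langle v_+,Y\rangle=2C_1\e N_r\|v_+\|_\infty$. Then at least half of the $x$ have some $z$ with $\langle v_+,z\rangle\le0$; this is trivial if $v_+=0$. Either $z$ or its flip also has $\langle v_-,\cdot\rangle\le0$. So Proposition~\ref{prop:balance} applies with $\beta=1/4$.

We obtain a factorization of $g$ into $N\le(1+O(\e))n/L$ blocks, with $\|Q-N\lambda\otimes\lambda\|\le O(\e)n/L$. The sum of the pair counts of the $x_i$ is within $n^{1-\e/6}$ of a flip-invariant vector. Taking marginals, we can match all blocks of the $x_i$ except for $2n^{1-\e/6}+2n/r_0+|B_L|$. The remainder is again $o(n/\log n)$, and Proposition~\ref{prop:factor} gives $\scl(g)\le(1/12+O(\e))n/L$.
\end{proof}

\subsection{Homology}

\begin{theorem}[Geodesic concentration]\label{thm:geodesic}
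In the geodesic model, for each $\e>0$ there is $c>0$ so that, for large $n$, at most $e^{-n^c}|B_n|$ elements of $B_n\cap[G,G]$ violate \eqref{eq:main}.

There is $\Delta$, independent of $\e$, so that if $g$ is uniform among the elements of $[G,G]$ with $n-\Delta\le|g|\le n$, then \eqref{eq:main} holds with probability at least $1-e^{-n^c}$. The same holds for any larger $\Delta$.
\end{theorem}
\begin{proof}
The first claim follows from Propositions~\ref{prop:lower} and~\ref{prop:geoupper}.

Let $b$ be the rank of $H_1(G)$, and let $C_2$ be a large constant. There are at least $ce^{hn/2}$ elements with length in $[n/2-2C_2,n/2-C_2]$, and they lie in at most $Cn^b$ homology classes. By Cauchy--Schwarz, at least $cn^{-b}e^{hn}$ pairs $x,y$ of them are homologous. Let $e$ be a connector for $x$ and $y^{-1}$. Then $xey^{-1}e^{-1}$ lies in $[G,G]$, has length in $[n-\Delta,n]$ for a fixed $\Delta$, and arises from boundedly many pairs. So conditioning costs only a polynomial factor, which we absorb by decreasing $c$.
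\end{proof}

\begin{corollary}\label{cor:manifold}
Let $M$ be a closed hyperbolic manifold of dimension $d\ge2$, and fix $\Delta,\e>0$. Choose uniformly a primitive, homologically trivial closed geodesic with length in $[n-\Delta,n]$. For some $c>0$ and all large $n$, it satisfies \eqref{eq:main} with $h=d-1$, with probability at least $1-e^{-n^c}$.
\end{corollary}
\begin{proof}
Each such geodesic has a representative in $B_{n+C}$, so at most $Ce^{hn-n^c}$ of them fail. By Phillips--Sarnak \cite{PS}, the number of primitive homologically trivial closed geodesics of length at most $n$ is asymptotic to a positive multiple of $e^{hn}/n^{1+b_1(M)/2}$. The number with length in $[n-\Delta,n]$ is therefore of the same order.
\end{proof}

\section{$\scl$ of random walks in groups}\label{sec:walk}

We use McDiarmid's inequality \cite{McD}. Suppose a function of $n$ independent variables changes by at most $C$ when one variable changes. Then it deviates from its mean by $t$ or more with probability at most $2e^{-2t^2/C^2n}$.

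\subsection{Concentration}

For even $n$, the walk ends in $[G,G]$ with probability at least $(n+1)^{-|S|}$. Indeed, the homology class at time $n/2$ has a symmetric law taking at most $(n+1)^{|S|}$ values, and we apply Cauchy--Schwarz.

\begin{lemma}\label{lem:concentration}
Let $g_1,\dots,g_d$ be independent walks of even lengths at most $n$, conditioned to lie in $[G,G]$. Let $\Phi$ be $\cl(g_1)$, or $\scl(\sum t_ig_i)$ for fixed $t_i\in[-1,1]$. Suppose $\Phi$ lies in an interval $J$ with probability at least $1/2$. Then for each $\e>0$ and large $n$, $\Phi$ is within $\e n/\log n$ of $J$ with probability at least $1-e^{-cn/\log^2n}$.
\end{lemma}
\begin{proof}
For unconditioned $g_i$ define
$$\tilde\Phi(g_1,\dots,g_d)=\inf\Bigl(\Phi(g_1y_1,\dots,g_dy_d)+C\sum|y_i|_S\Bigr),$$
where $y_i\in\langle S\rangle$ and $g_iy_i\in[G,G]$, and $C$ is from Lemma~\ref{lem:linear}. That lemma shows that $\tilde\Phi=\Phi$ when all $g_i\in[G,G]$.

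Changing one step of a walk multiplies $g_i$ by a conjugate of some $s$ with $|s|_S\le2$. Replacing $y_i$ by $s^{-1}y_i$ then changes $g_iy_i$ by only one commutator. So $\tilde\Phi$ changes by at most $2C+1$, and McDiarmid's inequality applies.

Without conditioning, $\tilde\Phi\in J$ with probability at least $n^{-C}$. Hence $\Ex\tilde\Phi$ is within $C\sqrt{n\log n}$ of $J$. Apply the inequality again with $t=\e n/(2\log n)$, and then condition.
\end{proof}

\subsection{Sharp bounds}

\begin{theorem}[Entropy upper bound]\label{thm:universal}
In the walk model on any group, let $n$ be even and condition on $g\in[G,G]$. For each $\e>0$ there is $c>0$ so that, for large $n$, with probability at least $1-e^{-cn/\log^2n}$,
$$\scl(g)\le(h/6+\e)n/\log n\quad\text{and}\quad\cl(g)\le(h/4+\e)n/\log n.$$
\end{theorem}
\begin{proof}
Take $j=1$ for $\cl$ and $j=2$ for $\scl$. Put $L=\lfloor(1-\e)\log n/(j(h+\e))\rfloor$ and $\lambda=\mu^{*L}$. The symmetric set $E=\{u:\lambda(u)\ge e^{-(h+\e)L}\}$ satisfies $|E|^j\le n^{1-\e}$.

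Choose $k$ with $H(\mu^{*k})/k<h+\e/2$. If $u$ is a product of $L$ steps, then $-\log\lambda(u)$ is at most a constant plus the sum of $-\log\mu^{*k}$ over its successive subproducts of length $k$. These terms are bounded and independent. By Hoeffding's inequality, $\lambda(G\setminus E)\le n^{-c}$.

Cut the unconditioned walk into $N=\lceil n/L\rceil$ blocks of length $L$, the last possibly shorter. Let $Q_j$ count the $j$-tuples of consecutive blocks, and put $\Xi=\|Q_j-N\lambda^{\otimes j}\|$. Each coordinate of $Q_j$ has variance at most three times its mean. By Cauchy--Schwarz,
$$\Ex\,\Xi\le C\sqrt{N|E|^j}+CNn^{-c}\le n^{1-c}.$$
Changing one block changes $\Xi$ by at most $4$. So $\Xi\le n^{1-c}+n^{3/4}$ with probability at least $1-e^{-c\sqrt n}$, and such a bound survives conditioning.

Since $\lambda$ is symmetric, we can match all but $C(\Xi+|E|+Nn^{-c})$ blocks. The remainder is then $o(n/\log n)$. Proposition~\ref{prop:factor} gives $\cl(g)\le N/4+o(n/\log n)$ when $j=1$, and $\scl(g)\le N/12+o(n/\log n)$ when $j=2$. Decrease $\e$ and apply Lemma~\ref{lem:concentration}.
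\end{proof}

\begin{theorem}[Walk concentration]\label{thm:walk}
Let $g$ come from a WPD walk of even length $n$, conditioned on $g\in[G,G]$. For each $\e>0$ there is $c>0$ so that, for large $n$, \eqref{eq:main} holds with probability at least $1-e^{-cn/\log^2n}$.
\end{theorem}
\begin{proof}
The probability bound in Proposition~\ref{prop:lower} survives conditioning. Combine it with Theorem~\ref{thm:universal} and Lemma~\ref{lem:concentration}.
\end{proof}

\begin{remark}
If $G$ is perfect, no conditioning is needed, and each step changes $\cl$ and $\scl$ by a bounded amount. By Borel--Cantelli, the two limits $h/6$ and $h/4$ then hold along almost every sample path. This applies to mapping class groups of closed surfaces of genus at least $3$.
\end{remark}

\subsection{The norm on a random subspace}

\begin{theorem}[Random norm]\label{thm:norm}
Fix $d$, $\Lambda$ and $\e$. Let $g_1,\dots,g_d$ be independent, of lengths $n_i\in[n/\Lambda,n]$, chosen and conditioned as in Theorem~\ref{thm:geodesic} or Theorem~\ref{thm:walk}. For large $n$, with a probability bound of the same form as in that theorem, all real $t_i$ satisfy
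$$\Bigl|\scl\Bigl(\sum t_ig_i\Bigr)\frac{\log n}n-\frac h6\sum|t_i|\frac{n_i}n\Bigr|\le\e\sum|t_i|.$$
\end{theorem}
\begin{proof}
The upper bound follows from the triangle inequality and the case $d=1$. The lower bound is Proposition~\ref{prop:lower}. This gives probability $1-e^{-n^c}$ in both models.

For walks, apply Lemma~\ref{lem:concentration} to each point of a fine finite net in $\{\sum|t_i|=1\}$ which contains the coordinate vectors. Since then $\scl(g_i)\le Cn/\log n$ for each $i$, the estimate extends from the net to all $t$.
\end{proof}

\subsection{Between $\cl$ and $\scl$}

The gap between $1/4$ and $1/6$ comes from Step 4 of Proposition~\ref{prop:lower}. When each window appears only once on the boundary, the triangulation alone determines the labels. Our arguments do not say how many copies of $g$ are needed to close this gap.

\begin{question}
For fixed $k\ge2$, does $\cl(g^k)\log n/(kn)$ concentrate? Is the limit already $h/6$ for some finite $k$?
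\end{question}

\end{document}
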